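\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Smooth and analytic isometric embeddings]
{A gap between smooth and analytic isometric embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed real analytic Riemannian manifold can be realized in a Euclidean
space both smoothly and analytically. We show that the analytic
realization may need almost twice as many dimensions as the smooth one.
For every $n\ge 4$ we construct a closed real analytic Riemannian
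$n$-manifold that has a $C^\infty$ isometric embedding into $\R^{n+2}$
and no real analytic isometric immersion into $\R^{2n-2}$.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Nash proved in~\cite{N2} that every closed smooth Riemannian manifold has a
smooth isometric embedding into a Euclidean space. Ten years later he
showed that the embedding can be chosen real analytic if the metric
is real analytic~\cite{N3}; see also~\cite{GJ}.
The relation between the two categories was studied in depth by
Gromov~\cite{G1,G2}. The basic fact is that a free smooth isometric
immersion of a closed analytic manifold can be perturbed to an analytic
isometric immersion into the same space.

In low codimension there are no free maps, and smooth immersions are
usually glued from pieces by means of cut-off functions. Still, in
well-known cases an analytic immersion was later found in the same
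dimension. A flat M\"obius band in $\R^3$ was assembled by
Sadowsky~\cite{S} from planar and cylindrical pieces, and an analytic one
was given by Wunderlich~\cite{W}. A smooth isometric immersion of the
hyperbolic plane into $\R^4$ follows from the recent preprint~\cite{O}, and
Guimar\~aes has just constructed a proper analytic embedding~\cite{Gu}.

Lower regularity does make a difference, even for analytic metrics.
For $C^1$ maps this is the content of~\cite{N1}, and Iaia~\cite{I} found an
analytic metric of nonnegative curvature on $S^2$ whose convex realization
in $\R^3$ is not of class $C^3$. This leaves the following question.
\emph{If a real analytic Riemannian manifold has a $C^\infty$ isometric
embedding into $\R^N$, does it have a real analytic isometric immersion
into $\R^N$?} The analytic immersion is not required to be close to the
smooth one, so the question cannot be answered by exhibiting a smooth map
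without analytic approximations. As far as we know, no counterexample was
available.

We prove that the answer is negative for closed manifolds, already in
codimension two, and that no bounded number of additional dimensions is
enough.

The local part of the argument belongs to the theory of compositions of
isometric immersions. It rests on Moore's flat bilinear forms~\cite{M} and
on the work of Dajczer and Tojeiro~\cite{DT} and Dajczer and
Florit~\cite{DF}. Roughly speaking, an isometric deformation of a
nondegenerate hypersurface in low codimension is generically induced by a
deformation of the flat ambient space, and the latter moves a family of
affine planes rigidly~\cite{CK}. What is new here is a closed manifold on which
these planes cannot be continued analytically.

\subsection*{The content of the paper}

We fix $n\ge 4$ and put $E=\R^{n+1}$. The words ``smooth'' and
``analytic'' mean $C^\infty$ and real analytic. The result,
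Theorem~\ref{main}, is that some closed analytic Riemannian $n$-manifold $M$
has a smooth isometric embedding into $\R^{n+2}$ and no analytic
isometric immersion into $\R^{2n-2}$.

The manifold $M$ is the unit sphere of $E$ with many thin handles. Each
handle leaves the sphere radially, makes a turn in the extra
dimension, and comes back very close to its starting point. All this
happens inside a flat hypersurface of $\R^{n+2}$. When that hypersurface
is unrolled into $E$, a handle becomes a straight tube, and its two ends
move far apart.

An analytic isometric immersion of $M$ into $\R^{2n-2}$ would move certain
plane sections of the unrolled manifold rigidly. No such section can run
through a handle, since the ends of the handle are close in $M$. We place
the handles so that every section passing near the center of the sphere
does run through one of them. Thus all the rigid sections stay away from the
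center, and this is excluded by a degree argument.

Section~\ref{local} contains the local theory, with proofs.
Section~\ref{example} is devoted to the construction of $M$.
In Section~\ref{global} we extend the family of rigid sections over its
singular set and prove the lemma on degrees.
These ingredients are put together in Section~\ref{final}.

\section{Isometric deformations of a hypersurface}\label{local}

In this section $M$ is any connected analytic Riemannian $n$-manifold with
two analytic isometric immersions
\[
\varphi\colon M\to E,\qquad f\colon M\to\R^{2n-2}.
\]
Let $\nu$ be a local unit normal of $\varphi$, let $A$ be the corresponding
scalar second fundamental form, and let $\alpha$ be the second fundamental
form of $f$. We assume that \emph{$A$ is definite at some point}. Then $A$ is
nondegenerate on an open dense set.

\subsection{The Gauss equation}
The following lemma and its proof come from Moore's theory~\cite{M}.

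\begin{lem}\label{gauss}
At a point where $A$ is nondegenerate there is a unit normal vector $\xi$
of $f$ such that
\[
\alpha=A\,\xi+\gamma,\qquad \gamma\perp\xi,
\]
and the space $\Delta=\{Z:\gamma(Z,\cdot)=0\}$ has dimension at least $2$.
\end{lem}

\begin{proof}
The form $\beta=(A,\alpha)$ takes values in $\R\oplus\R^{n-2}$. We give this
space the Lorentzian product $(\,,)$ that is negative on the first summand.
The Gauss equations of $\varphi$ and $f$ give
\begin{equation}\label{flat}
(\beta(X,Y),\beta(Z,T))=(\beta(X,T),\beta(Z,Y)).
\end{equation}
Choose $X$ such that $\beta_X=\beta(X,\cdot)$ has maximal rank, and put
$K=\ker\beta_X$. The target has dimension $n-1$, so $K\ne0$.

Let $Z\in K$. For $t\neq 0$ the vector $\beta(Y,Z)=t^{-1}\beta_{X+tY}(Z)$
lies in $\im\beta_{X+tY}$. By maximality of the rank these images tend to
$\im\beta_X$ as $t\to0$. Hence $\beta(Y,Z)\in\im\beta_X$. By~\eqref{flat}
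the same vector is orthogonal to $\im\beta_X$. So all these vectors span a
totally null subspace, which is nonzero because $A$ is nondegenerate. In a
Lorentzian space it must be a line, spanned by $\zeta=(1,\xi)$ with
$|\xi|=1$. Thus
\begin{equation}\label{onK}
\beta(Y,Z)=A(Y,Z)\,\zeta\qquad (Z\in K).
\end{equation}
Moreover $\im\beta_X\subset\zeta^\perp$, and therefore $\dim K\ge2$.

Put $b=(\beta,\zeta)=\bra\alpha,\xi\ket-A$. From~\eqref{flat}
and~\eqref{onK} we get $b(T,\cdot)\wedge A(Z,\cdot)=0$ for all $T$ and all
$Z\in K$. Among the covectors $A(Z,\cdot)$ there are two independent ones,
so $b=0$. This means that $\gamma=\alpha-A\xi$ is orthogonal to $\xi$.
Finally, $K\subset\Delta$ by~\eqref{onK}.
\end{proof}

\subsection{Null planes}
Consider the map
\[
\Phi=(\varphi,f)\colon M\to W=E\oplus\R^{2n-2}
\]
and the quadratic form $|y|^2-|x|^2$ of a vector $(x,y)\in W$. We call an
affine plane in $W$ \emph{null} if this form vanishes on its direction space.
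A null plane projects injectively to $E$. If it contains $\Phi(p)$ and
$\Phi(q)$, then
\begin{equation}\label{chord}
|f(p)-f(q)|=|\varphi(p)-\varphi(q)|.
\end{equation}

Let $O^k(p)\subset W$ be the span of the derivatives of $\Phi$ at $p$ of
orders $1,\dots,k$. We set
\[
L(p)=O^2(p)\cap O^3(p)^\perp,\qquad \Lambda(p)=\Phi(p)+L(p).
\]
The plane $\Lambda(p)$ is null. Its projection to $E$ is denoted by $\Pi(p)$.

\begin{lem}\label{theta}
There is a canonically defined analytic homomorphism $\theta$ from a
vector bundle on $M$ to $M\times W$ whose image is $L(p)$ for all $p$ in an
open dense set.
\end{lem}

\begin{proof}
Let $D^k$ be the bundle of differential operators of order at most $k$ that
annihilate constants. Define a pairing of $D^2$ with $D^3$ by
$G(v,w)=(v\Phi,w\Phi)$. Then $L$ is the image of the left kernel of $G$ under
$v\mapsto v\Phi$. Let $s$ be the maximal rank of $G$, and define $\theta$ on
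$\bigwedge^{s+1}D^2\otimes\bigwedge^sD^3$ by
\[
v_0\wedge\dots\wedge v_s\otimes w_1\wedge\dots\wedge w_s\ \longmapsto\
\sum_{i=0}^s(-1)^i\det\bigl(G(v_a,w_b)\bigr)_{a\ne i}\;v_i\Phi .
\]
By Cramer's rule the image is $L$ wherever $G$ has rank $s$.
\end{proof}

We denote by $d$ the maximal rank of $\theta$.

\begin{prop}\label{generic}
We have $d\ge3$. There is an open dense set $U\subset M$ on which $\Lambda$
is an analytic map to the Grassmannian of affine $d$-planes of $W$, and the
following holds at every $p\in U$.

$a)$ The differential of $\Lambda$ has rank less than $n$.

$b)$ The map $\varphi$ is transversal to $\Pi(p)$ at $p$, and $\Phi$ sends
a neighborhood of $p$ in $\varphi^{-1}(\Pi(p))$ into $\Lambda(p)$.
\end{prop}

\begin{proof}
We work on an open dense set $U$ where $A$ is nondegenerate, $\theta$ has
rank $d$ and image $L$, and $\dim O^2$ is locally constant. By
Lemma~\ref{gauss},
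\[
\nabla d\Phi=(A\nu,\alpha)=A\cdot(\nu,\xi)+(0,\gamma).
\]
Taking one argument in $\Delta$, we see that $(\nu,\xi)\in O^2$. Hence
\[
O^2=R\oplus(0,\Gamma),\qquad R=\Phi_*TM\oplus\R\,(\nu,\xi),
\]
where $\Gamma$ is the span of the values of $\gamma$. The space $R$ is
totally null and orthogonal to the positive definite space $(0,\Gamma)$.
So $R=O^2\cap(O^2)^\perp$. In particular $L\subset R$, and $R$, $\xi$,
$\gamma$ are analytic on $U$. Passing to a smaller open dense set, we assume
that $m=\dim\Delta$ is locally constant.

The derivatives of the sections of $R$, taken modulo $R$, are
\begin{equation}\label{dR}
\partial_X(\Phi_*Y)\equiv(0,\gamma(X,Y)),\qquad
\partial_X(\nu,\xi)\equiv(0,\nabla^\perp_X\xi).
\end{equation}
The Codazzi equations of $f$ and $\varphi$ say that
\begin{equation}\label{codazzi}
A(Y,Z)\nabla_X^\perp\xi+(\nabla_X\gamma)(Y,Z)
\quad\text{is symmetric in $X$ and $Y$.}
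\end{equation}
If $Z$ is a section of $\Delta$, then
$(\nabla_X\gamma)(Y,Z)=-\gamma(Y,\nabla_XZ)\in\Gamma$. Thus the $1$-form
$\nabla^\perp\xi$ modulo $\Gamma$ has zero exterior product with
$A(Z,\cdot)$. Since $m\ge2$, we conclude that
$\nabla^\perp_X\xi\in\Gamma$ for all $X$. The $\xi$-component
of~\eqref{codazzi} reads
\[
\bra\gamma(Y,Z),\nabla_X^\perp\xi\ket=\bra\gamma(X,Z),\nabla_Y^\perp\xi\ket
\]
for arbitrary $X,Y,Z$. For $X\in\Delta$ it shows that $\nabla^\perp_X\xi$ is
also orthogonal to $\Gamma$, and so vanishes.

By~\eqref{dR}, $\Delta$ is therefore the kernel of the differential of the
map $p\mapsto R(p)$. Locally this map factors through a submersion whose
fibers, the \emph{leaves}, are tangent to $\Delta$.

Let $y$ and $z$ be sections of $R$ and $O^2$. We have shown that
$\partial_Xy\in O^2$, and $(\partial_Xy,z)=-(y,\partial_Xz)$. The vectors
$z$ and $\partial_Xz$ span $O^3$. Hence $y(p)\in L(p)$ if and only if
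$\partial_Xy\in R(p)$ for all $X\in T_pM$. This description of $L$ involves
only the family of subspaces $R$, so $L$ is constant along the leaves.
Together with~\eqref{dR} it also gives $L\cap\Phi_*TM=\Phi_*\Delta$. It
follows that $\Lambda$ is constant along the leaves, which proves $a)$. It
also follows that $d=m$ or $d=m+1$.

Suppose that $d=m$ on some open set. There the $E$-component of $\theta$ is
orthogonal to $\nu$, and by analyticity this holds on all of $M$. Then
$L=\Phi_*\Delta$ throughout $U$, and $\varphi$ maps each leaf onto an open
subset of an affine $m$-plane. This is impossible where $A$ is definite.
Thus $d=m+1\ge3$ and $L\not\subset\Phi_*TM$, so $\varphi$ is transversal to
$\Pi(p)$ at $p$. Near $p$ the set $\varphi^{-1}(\Pi(p))$ is an $m$-manifold
containing the leaf through $p$, and hence coincides with it. This
proves~$b)$.
\end{proof}

\section{A sphere with handles in a flat hypersurface}\label{example}

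Let $B$ be the closed unit ball of $E$ and $S=\partial B$. The construction
depends on a small number $r>0$, and we put
\[
\ell=r^{2/3},\qquad\text{so that}\qquad \ell^2\ll r\ll\ell .
\]
All statements below are made for sufficiently small $r$. The symbols $O$
and $o$ refer to $r\to0$ with $n$ fixed.

\subsection{Positions of the handles}
We choose them by the usual probabilistic argument for
$\varepsilon$-nets.

\begin{lem}\label{net}
There are points $e_1,\dots,e_k\in S$, at mutual distances greater than
$100r$, such that every round circle in $S$ of radius at least $1/2$ passes
within $r/4$ of one of them.
\end{lem}

\begin{proof}
Let $Y$ be a maximal $r/10$-separated subset of $S$. Mark its points
independently with probability $1/2$. Keep a marked point if there is no
other marked point within distance $100r$. A ball of radius $100r$ contains
$O(1)$ points of $Y$, so each point is kept with probability at least some
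$q>0$ that depends only on $n$. These events are independent for points at
mutual distances greater than $200r$.

Within $r/10$ of a given circle of radius at least $1/2$ there are at
least $c/r$ points of $Y$ at such mutual distances, where $c>0$ is an absolute
constant. The probability that none of them is kept is at most
$(1-q)^{c/r}$. A circle $x+u\cos t+v\sin t$ is given by a point
$(x,u,v)$ of a bounded subset of $E^3$. So there are $O(r^{-3n-3})$ of our
circles that approximate all the others within Hausdorff distance $r/10$.
Since $r^{-3n-3}(1-q)^{c/r}\to0$, with positive probability the kept points
have the required property.
\end{proof}

\subsection{Ribbons}\label{ribbons}
We now attach a flat ribbon to $B$ near each $e_i$. As in~\cite{S}, the
ribbon is turned around an oblique cylinder.

Choose a smooth even function $\tau\colon\R\to(-\pi/2,\pi/2]$ with the
following properties. It vanishes for $|s|\ge\ell/2$. The set
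$\{\tau=\pi/2\}$ is an interval with $0$ in its interior, and
$\int(1-\cos\tau)<r$. The odd function $\mu(s)=\int_0^s\sin\tau$ is positive
on $(0,\ell/2)$ and vanishes at $\ell/2$. (Let $\tau$ drop quickly from
$\pi/2$ to $0$ and then take small negative values.) Put
\[
\lambda(s)=-|s|-\int_{|s|}^\infty(1-\cos\tau).
\]
Then $(\lambda,\mu)$ is a smooth plane curve of unit speed. It equals
$(-|s|,0)$ for $|s|\ge\ell/2$, and $|\lambda(s)+|s||<r$ everywhere.
The only pairs of parameters with the same image are $\pm s$ with
$|s|\ge\ell/2$.

Fix $i$. Choose $e_i'\in S$ with $|e_i'-e_i|=10r$, and put
$a_i=(1+\ell)e_i$. Let $\rho_i$ be the reflection of $E$ in a hyperplane
through $a_i$ that sends the ray $a_i+\R_+e_i$ to the ray from $a_i$ through
$e_i'$. The hyperplane has a unit normal $w_i=e_i+o(1)$. The point
$e_i''=\rho_i(e_i')$ lies on the axis $\R e_i$, and the segment
$I_i=[e_i,e_i'']$ has length $2\ell+o(\ell)$. Define
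$F_i\colon E\to E\oplus\R=\R^{n+2}$ by
\[
F_i(x)=\bigl(x+(\lambda(s)-s)w_i,\ \mu(s)\bigr),\qquad s=\bra x-a_i,w_i\ket .
\]
This is a smooth isometric immersion. We identify $E$ with $E\oplus0$. Then
$F_i$ is the identity for $s\le-\ell/2$ and equals $\rho_i$ for
$s\ge\ell/2$. Let $Z_i$ be the open $2r$-neighborhood of $I_i$ in $E$, and
put
\[
X=\{x\in E:|x|<1+r\}\cup F_1(Z_1)\cup\dots\cup F_k(Z_k).
\]
We write $h(x,t)=x/|x|$ for $(x,t)\in E\oplus\R$ with $x\ne0$.

\begin{lem}\label{X}
The set $X$ is a smooth embedded flat hypersurface of $\R^{n+2}$. The map $h$
sends $F_i(Z_i)$ into the ball of radius $20r$ about $e_i$.
\end{lem}

\begin{proof}
The projection of $F_i(Z_i)$ to $E$ lies within $3r$ of the broken line
$[e_i,a_i]\cup[a_i,e_i']$. This gives the second claim, and shows that
different ribbons have disjoint closures.

Suppose that two different points of $\overline{Z_i}$ have the same image.
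Then they are $x$ and $\rho_i(x)$, with $|x-a_i|\ge\ell/2$. So $x$ is within
$2r$ of both lines $\R e_i$ and $\rho_i(\R e_i)$. These lines meet at $a_i$
at the angle $(10+o(1))r/\ell$. Hence the point of the first line nearest to
$x$ is at distance at least $(5+o(1))r>4r$ from the second line, a
contradiction. Thus $F_i$ embeds $\overline{Z_i}$.

Finally, the part of the ribbon with $|s|\le\ell/2$ is at distance at least
$\ell/3$ from $B$, and the rest lies in $E$. So near the ball $|x|\le 1+r$
the set $X$ is an open subset of $E$.
\end{proof}

The local isometries from $X$ to $E$ form an analytic atlas in which the
metric of $X$ is analytic. We always use this analytic structure. The
inclusion $X\subset\R^{n+2}$ is smooth with respect to it, but not
analytic.

\subsection{The manifold and its plane sections}
Take the union of $B$ with the images under $F_i$ of the closed
$r$-neighborhoods of the segments $I_i$. Its boundary in $X$ has corners
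near $e_i$ and $e_i'$. We round them off within distance $2r$ of these
points, changing lengths by a bounded factor. Near $e_i$ we do it
symmetrically about the axis $\R e_i$, keeping the distance from the axis at
least $r$. The result is a closed connected smooth hypersurface
$M_0\subset X$ that bounds a compact domain.

Let $S_0$ be the sphere $S$ with the open balls of radius $3r$ about all
$e_i$ and $e_i'$ removed. Then $M_0$ is the union of $S_0$ and $k$
\emph{handles} $H_i\cong S^{n-1}\times[0,1]$. The map $h\colon M_0\to S$ is the
identity on $S_0$ and sends $H_i$ into the ball of radius $20r$ about $e_i$.
Hence $h$ has degree $1$ modulo $2$.

The universal cover $\wt M_0$ is a tree of copies of $S_0$ joined by copies
of the handles. We fix one copy $\wt S_0$. Its union with the $2k$ adjacent
handles is called the \emph{star} of $\wt S_0$. The developing map of $X$
gives an isometric immersion
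\[
\varphi_0\colon\wt M_0\to E,
\]
which we normalize to be the inclusion on $\wt S_0$. It is equivariant with
respect to an action of $\pi_1(M_0)$ on $E$ by isometries. The copy of $H_i$
attached to $\wt S_0$ near $e_i$ is mapped to a straight tube within $3r$ of
$I_i$. The copy attached near $e_i'$ is mapped within $3r$ of $\rho_i(I_i)$.

Write $M_0$ as a regular zero set of a smooth function on $X$. By Grauert's
theorem~\cite{Gr}, $X$ has an analytic embedding into some Euclidean space.
So this function is a limit of analytic functions in the $C^\infty$ topology
on compact sets. Their zero sets near $M_0$ are closed analytic
hypersurfaces $M_j\subset X$ converging to $M_0$. We give them the induced
metrics, which are analytic, and identify them with $M_0$ by the normal
projection. In this way $h$, $\wt S_0$ and the handles are transferred to
$M_j$ and $\wt M_j$. The developing maps $\varphi_j\colon\wt M_j\to E$ are
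analytic and converge to $\varphi_0$ smoothly on compact sets.

We call a pair of points $p,q\in\wt M_j$ \emph{stretched} if
$|\varphi_j(p)-\varphi_j(q)|$ is greater than the distance between their
images in $M_j$. For an affine plane $\Pi\subset E$, a \emph{$\Pi$-path} is a
path in $\varphi_j^{-1}(\Pi)$ along which $\varphi_j$ is transversal to $\Pi$.

\begin{prop}\label{M}
For $j$ large enough the manifold $M=M_j$ and the map $\varphi=\varphi_j$ have
the following properties.

$a)$ The second fundamental form of $\varphi$ is definite at some point.

$b)$ On the star of $\wt S_0$ we have $|\varphi-h|<3\ell$.

$c)$ Two points on opposite ends of a handle of $\wt M$ form a stretched pair.

$d)$ Let $\Pi$ be a plane of dimension at least $3$ with
$\dist(0,\Pi)\le4\ell$, and let $p\in\wt S_0\cap\varphi^{-1}(\Pi)$. Then some
$\Pi$-path starting at $p$ contains a stretched pair.
\end{prop}

\begin{proof}
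We first treat $j=0$. Properties $a)$ and $b)$ are clear from the
construction. Consider the copy of $H_i$ that is developed along $I_i$.
Let $p$ and $q$ be points of it with
\begin{equation}\label{ends}
|\varphi_0(p)-e_i|\le5r,\qquad|\varphi_0(q)-e_i''|\le5r .
\end{equation}
Then $|\varphi_0(p)-\varphi_0(q)|=2\ell+o(\ell)$. Their images in $M_0$ lie at
the two feet of the handle, and are joined across the sphere by a path of
length $O(r)$. So the pair is stretched. By equivariance this proves $c)$.

To prove $d)$, let $c$ be the point of $\Pi$ nearest to the origin. A
$2$-plane in $\Pi$ through $c$ meets $S$ in a circle of radius at least
$1/2$. By Lemma~\ref{net} this circle contains a point $y$ with
$|y-e_i|\le r/4$ for some $i$. The line through $c$ and $y$ lies in $\Pi$ and
has direction $e_i+O(\ell)$. For $|t-1|\le3\ell$ it therefore meets the
hyperplane $\bra x,e_i\ket=t$ transversally, at a point $y(t)$ with
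\[
|y(t)-te_i|\le r/4+O(\ell^2)<r/2 .
\]
From its end on $\wt S_0$ up to the height $t=|e_i''|-4r$, the developed handle
is a hypersurface of revolution about $\R e_i$. Its parallels are
$(n-1)$-spheres of radius at least $r$, so a parallel at height $t$
surrounds the point $y(t)$ in its hyperplane. Hence $\Pi$ is transversal to
each parallel, and all the more to the handle.

Fix a vector $v\ne0$ parallel to $\Pi$ and orthogonal to $e_i$. A parallel at
height $t$ meets the ray $y(t)+\R_+v$ in exactly one point. These points form
a $\Pi$-path that starts on $\wt S_0$, and its endpoints
satisfy~\eqref{ends}. The set $\Pi\cap S_0$ is a round sphere of dimension at
least $2$ with some small caps removed, and the caps have disjoint closures.
So it is path connected, and $\Pi$ is transversal to $S$ along it. Joining
$p$ within this set to the beginning of our path, we obtain $d)$ for $j=0$.

Properties $a)$--$c)$ hold for large $j$ by compactness and equivariance.
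Suppose that $d)$ fails for $(\Pi_j,p_j)$ with $j\to\infty$. We may assume that
the planes have the same dimension and that $(\Pi_j,p_j)\to(\Pi,p)$. Take the
$\Pi$-path for $\varphi_0$ constructed above. By transversality and the
implicit function theorem, it is a uniform limit of $\Pi_j$-paths for
$\varphi_j$ that start at $p_j$. Being stretched is a strict inequality, so
for large $j$ these paths contain stretched pairs. This contradiction
finishes the proof.
\end{proof}

\section{The global family of null planes}\label{global}

From now on $M$ and $\varphi\colon\wt M\to E$ are as in Proposition~\ref{M}.

\subsection{Extension over the singular set}
Suppose that $f\colon M\to\R^{2n-2}$ is an analytic isometric immersion. The
results of Section~\ref{local} apply to the map $\Phi=(\varphi,f)$ on $\wt M$.
This map is equivariant, with $\pi_1(M)$ acting trivially on $\R^{2n-2}$.

We use Hironaka's principalization theorem~\cite{H} in the real analytic
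form given in~\cite{BM}. Let $\mathcal I\ne0$ be a locally finitely generated
sheaf of ideals on a closed connected analytic manifold $M$. Then there is a
finite composition $\sigma\colon M'\to M$ of blowings-up with smooth centers
such that $\mathcal I\cdot\mathcal O_{M'}$ is locally principal. In
particular, $M'$ is a closed analytic manifold and $\sigma$ is a
diffeomorphism over an open dense set whose preimage is dense. So $\sigma$
has degree $1$ modulo $2$. We denote by $\wt M'\to M'$ the covering induced
from $\wt M\to M$, and keep the letter $\sigma$ for the map $\wt M'\to\wt M$.

\begin{prop}\label{extension}
For a suitable $\sigma$, the map $\Lambda\circ\sigma$ extends from an open
dense set to an equivariant analytic map $\Lambda'$ from $\wt M'$ to the
Grassmannian of affine $d$-planes of $W$. Let $\Pi'(z)$ be the projection of
$\Lambda'(z)$ to $E$. For every $z\in\wt M'$ the following holds.

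$a)$ The plane $\Lambda'(z)$ is null and contains $\Phi(\sigma(z))$.

$b)$ The differential of $\Lambda'$ at $z$ has rank less than $n$.

$c)$ Every $\Pi'(z)$-path starting at $\sigma(z)$ is mapped by $\Phi$ into
$\Lambda'(z)$.
\end{prop}

\begin{proof}
The homomorphism $\theta$ of Lemma~\ref{theta} is equivariant. So the matrix
entries of $\bigwedge^d\theta$ generate a sheaf of ideals on $M$, and we
apply principalization to it. Locally on $\wt M'$ we get
$\sigma^*\bigwedge^d\theta=u\,\theta'$, where $u$ is an analytic function and
$\theta'$ is an analytic homomorphism without zeros. On a dense set the
image of $\theta'$ is the line $\bigwedge^dL$. By continuity this image is
everywhere a line spanned by a decomposable $d$-vector. Thus $L\circ\sigma$
extends analytically, and adding $\Phi\circ\sigma$ we obtain $\Lambda'$.
Equivariance, $a)$ and $b)$ hold on a dense set, and hence everywhere.

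Let $\Sigma$ be the set of points of $\varphi^{-1}(\Pi'(z))$ at which $\varphi$
is transversal to $\Pi'(z)$. It is an analytic manifold of dimension $d-1$,
and to prove $c)$ we may assume that $\sigma(z)\in\Sigma$. The condition
$\Phi\in\Lambda'(z)$ is a system of analytic equations on $\Sigma$. So it
suffices to verify it near $\sigma(z)$.

Choose $z_i\to z$ such that $\sigma(z_i)$ lies in the set $U$ of
Proposition~\ref{generic} and $\Lambda'(z_i)=\Lambda(\sigma(z_i))$. By the
implicit function theorem, for large $i$ there are analytic embeddings
$\psi_i$ of a fixed open $(d-1)$-ball into $\varphi^{-1}(\Pi'(z_i))$ whose
images contain $\sigma(z_i)$, and which converge to a parametrization $\psi$
of a neighborhood of $\sigma(z)$ in $\Sigma$. By
Proposition~\ref{generic}~$b)$, the map $\Phi\circ\psi_i$ takes values in
$\Lambda'(z_i)$ on a nonempty open set, and therefore on the whole ball. In
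the limit, $\Phi\circ\psi$ takes values in $\Lambda'(z)$.
\end{proof}

\subsection{A lemma on degrees}
The next lemma is a variant of the classical lower bound for the Urysohn
width of a sphere.

\begin{lem}\label{degree}
Let $P$ be a closed $n$-manifold and let $\wt P\to P$ be a regular covering
with group $G$. Let $\Psi\colon\wt P\to Q$ be a smooth $G$-equivariant map to a
manifold with a smooth $G$-action, of rank less than $n$ at every point. Let
$g\colon P\to S^n$ be continuous, and denote its pull-back to $\wt P$ by the
same letter. Suppose that every connected component of every fiber of $\Psi$
is compact and is mapped by $g$ into an open hemisphere. Then $g$ is
null-homotopic.
\end{lem}

\begin{proof}
Let $C$ be a component of $\Psi^{-1}(y)$, and choose a unit vector $u_C$ with
$\bra g,u_C\ket>0$ on $C$. A compact component of a locally compact Hausdorff
space has a basis of neighborhoods that are both compact and open. Applying
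this to $\Psi^{-1}(y)$, we find a relatively compact open set
$\Omega\subset\wt P$ such that
\[
C\subset\Omega\subset\{\bra g,u_C\ket>0\},\qquad y\notin\Psi(\partial\Omega).
\]
Take a smooth function $b\ge0$ on $Q$ that is positive at $y$ and vanishes
near the compact set $\Psi(\partial\Omega)$. The function equal to
$b\circ\Psi$ on $\Omega$ and to $0$ elsewhere is smooth and compactly
supported, and its differential vanishes on $\ker d\Psi$. The sum of its
$G$-translates is locally finite and defines a smooth function $\chi_C\ge0$
on $P$. The kernels of $d\Psi$ are permuted by $G$, so $d\chi_C$ vanishes on
them as well.

Finitely many of the sets $\{\chi_C>0\}$ cover $P$. The corresponding sum
$V=\sum\chi_Cu_C$ satisfies $\bra V,g\ket>0$. Hence $V/|V|$ is homotopic to
$g$. Its differential has a nonzero kernel at every point, so by Sard's
theorem it is not surjective. Therefore it is null-homotopic.
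\end{proof}

\section{The main theorem}\label{final}

It remains to compare the planes of Section~\ref{global} with the handles of
Section~\ref{example}.

\begin{prop}\label{none}
The manifold $M$ has no analytic isometric immersion into $\R^{2n-2}$.
\end{prop}

\begin{proof}
Suppose that $f$ is such an immersion, and take $\sigma$ and $\Lambda'$ from
Proposition~\ref{extension}. The map $f$ is defined on $M$ and does not
increase distances. So by~\eqref{chord},
\begin{equation}\label{key}
\text{no null plane contains the $\Phi$-images of a stretched pair.}
\end{equation}

We check that Lemma~\ref{degree} applies to $P=M'$, $\Psi=\Lambda'$ and
$g=h\circ\sigma$. Let $C$ be a component of a fiber of $\Lambda'$, and let
$\Pi$ be the value of $\Pi'$ on $C$. It has dimension $d\ge3$. The connected
set $\sigma(C)\subset\wt M$ is mapped by $\Phi$ into one null plane.
By~\eqref{key} and Proposition~\ref{M}~$c)$, it does not meet both ends of any
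handle. Up to a deck transformation there are two cases.

In the first case $\sigma(C)$ lies in one handle. Then $C$ is compact, since it
is closed and $\sigma$ is proper. The set $g(C)$ lies in a ball of radius
$20r$.

In the second case $\sigma(C)$ contains a point of $\wt S_0$. Then it lies in
the star of $\wt S_0$, and $C$ is again compact. If $\dist(0,\Pi)\le4\ell$,
then Proposition~\ref{M}~$d)$ gives a $\Pi$-path from this point that contains
a stretched pair. By Proposition~\ref{extension}~$c)$ the path is mapped into a
null plane, contrary to~\eqref{key}. Thus the point $c$ of $\Pi$ nearest to the
origin satisfies $|c|>4\ell$. Put $u=c/|c|$. On $\sigma(C)$ we have
$\varphi\in\Pi$, that is, $\bra\varphi,u\ket=|c|$. Now Proposition~\ref{M}~$b)$
gives
\[
\bra h,u\ket>|c|-3\ell>0\qquad\text{on }\sigma(C).
\]

In both cases $C$ is compact and $g(C)$ lies in an open hemisphere. By
Lemma~\ref{degree} the map $h\circ\sigma$ is null-homotopic. This is
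impossible, because $h$ and $\sigma$ both have degree $1$ modulo $2$.
\end{proof}

By Lemma~\ref{X}, the inclusion $M\subset X\subset\R^{n+2}$ is a smooth
isometric embedding. Together with Proposition~\ref{none} this proves our
result.

\begin{thm}\label{main}
For every $n\ge4$ there is a closed connected real analytic Riemannian
manifold of dimension $n$ that admits a $C^\infty$ isometric embedding into
$\R^{n+2}$ and admits no real analytic isometric immersion into $\R^N$ for any
$N\le2n-2$.
\end{thm}

\begin{rem}
The obstruction is global: the universal cover of $M$ has the analytic
isometric immersion $\varphi$ into $\R^{n+1}$. We do not know the least $N$ for
which $M$ itself has an analytic isometric immersion into $\R^N$. The argument
also leaves open whether the smooth and analytic dimensions can differ for
closed manifolds of dimension $2$ or $3$.
\end{rem}

\end{document}
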